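\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem*{rem*}{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\e{\varepsilon}
\def\Out{\operatorname{Out}}
\def\vol{\operatorname{vol}}

\title[Short conjugators and polynomial time]{Displacements of fully irreducible automorphisms of free groups: short conjugators and decision problems in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the level sets of the displacement function of a fully irreducible automorphism of the free group $F_n$, with constants that depend only on $n$. We show that the Lipschitz distance from a train track axis to a point of Outer space is bounded linearly by the distance that the point is moved. It follows that conjugate fully irreducible automorphisms have a conjugator of linearly bounded Lipschitz length.

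As an application, for each fixed $n$ we give algorithms which decide whether an element of $\Out(F_n)$ is fully irreducible, and which solve the conjugacy problem for fully irreducible elements, in time polynomial in the word length of the input. The stretch factor, generators of the centraliser and a train track representative of a power are also found in polynomial time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F=F_n$ be the free group with basis $x_1,\dots,x_n$. The rank $n\geq3$ is fixed throughout. For $\phi\in\Out(F)$ put
$$\|\phi\|=\sup_{g\neq1}\frac{\|\phi g\|}{\|g\|},$$
where $\|g\|$ is cyclically reduced length. This is the value at the standard rose of the displacement function $\lambda_\phi$ on Outer space $CV_n$.

Francaviglia and Martino \cite{FM} proved that the level sets $\{\lambda_\phi\leq\mu\}$ are connected. From this they obtained algorithms for two problems: recognising irreducible automorphisms, and deciding whether two of them are conjugate. Both algorithms search among all automorphisms whose norm is bounded by a polynomial in the norms of the input. A product of $m$ Nielsen generators may have norm exponential in $m$, so the size of the search space is doubly exponential in $m$. It is suggested in \cite[Section 2]{FM} that the geometry of $CV_n$ should lead to much faster procedures.

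Our main theorem confirms this for {\em fully irreducible} automorphisms, those with no periodic conjugacy class of proper free factors. It summarises Theorems~\ref{algtt}, \ref{algirr} and~\ref{algconj}.

\begin{thm*}[Polynomial time]
Let $\phi,\psi\in\Out(F_n)$ be given as words of length at most $m$ in a fixed finite generating set. In time polynomial in $m$ one can decide whether $\phi$ is fully irreducible and, if it is:
\begin{enumerate}
\item decide whether $\psi$ is conjugate to $\phi$, and find a conjugator;
\item find generators of the centraliser of $\phi$;
\item find the stretch factor of $\phi$, and a train track representative of a power of $\phi$.
\end{enumerate}
\end{thm*}

Automorphisms and graph maps are returned as straight-line programs. The input may also be given in that form, which can be much shorter than any word in the generators.

The geometric statement behind the theorem locates the level sets. Below, $\log\Lambda$ is the asymmetric Lipschitz metric, and $C$ depends only on $n$.

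\begin{thm*}[Level sets]
Let $\phi$ be fully irreducible, and let $X\in CV_n$ carry a train track representative of $\phi$, with its eigenmetric. For every $Y\in CV_n$ there is $j\in\Z$ with $\Lambda(\phi^jX,Y)\leq\lambda_\phi(Y)^C$.
\end{thm*}

\begin{cor*}[Short conjugators]
If $\phi$ and $\psi$ are conjugate and fully irreducible, then $\psi=\theta\phi\theta^{-1}$ for some $\theta$ with
$$\log\|\theta\|\leq C\,(\log\|\phi\|+\log\|\psi\|).$$
\end{cor*}

\medskip

The conjugacy problem for fully irreducible automorphisms was solved by Sela \cite{Se}, Los \cite{Los} and Lustig \cite{Lu}. Other classes are treated in \cite{Da,FH2,DFMT}. To our knowledge none of these solutions is known to be polynomial even in $\|\phi\|+\|\psi\|$. Full irreducibility was shown to be decidable by Kapovich \cite{Ka1}, and by Clay, Mangahas and Pettet \cite{CMP}. The best previous bound, due to Kapovich with an appendix by Bell \cite{Ka2}, is polynomial in the total length of the images of the $x_i$, hence exponential in $m$. For a single automorphism, the minimally displaced set and the axis bundle are known to be cocompact \cite{FMS,HM2}. What we need are estimates that are uniform in the automorphism.

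For mapping class groups, the counterpart of the corollary is the linear conjugator bound of Masur and Minsky for pseudo-Anosov elements \cite{MM}. The Nielsen--Thurston type can be found in polynomial time by work of Bell and Webb \cite{BW} and of Margalit, Strenner, Taylor and Yurtta\c{s} \cite{MSTY}.

\medskip

The main step of the proof is Theorem~\ref{thick}: if $\phi$ has stretch factor $\lambda$, then every weak train track of $\phi$, in the sense of Handel and Mosher \cite{HM2}, is $\lambda^{-C}$-thick. This shows that few iterations of $\phi$ are enough to see its attracting lamination, in any basis. We then find a train track by folding a power of $\phi$ part of the way. To compare two train tracks we use the segments along which two leaves overlap. These are intrinsic, and polynomially many of them suffice.

Several ingredients are adapted from earlier work. The idea of iterating a controlled number of times in order to reach a train track appears in \cite{MSTY}. Lemma~\ref{unfold} is sphere surgery \cite{Ha} written for trees, and our use of it is close to an argument of Bestvina and Feighn \cite[Section 6]{BF}. Lemma~\ref{oneV} is an approximate form of the Bestvina--Handel reduction to a single Nielsen path \cite{BH}. Compressed words were brought to $\operatorname{Aut}(F_n)$ by Schleimer \cite{Sch}, and compressed Stallings folding is due to Linton \cite{Lin}. We prove the version of the latter that we need in Section~\ref{sfold}. Lemma~\ref{overlaps} is related to known bounds on maximal repeats in compressed strings \cite{PL}.

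\begin{rem*}
Theorem~\ref{thick} is proved by contradiction. So the algorithm for a given $n$ involves constants which we do not compute, and we give no estimate for the degree of its running time. The conjugator bound concerns the Lipschitz metric; we do not claim it for the word metric. We do not treat conjugacy of automorphisms that are not fully irreducible.
\end{rem*}

\section{Algorithms}

We describe the algorithms first. The details, and the proofs that they work, are in Sections~\ref{stt} and~\ref{sappl}.

\begin{defn}
A {\em straight-line program} is a list of rules, each defining a new symbol as a letter or as the product of two earlier symbols. It represents the word obtained by expanding its last symbol, and a word given in this way is {\em compressed}. An automorphism is {\em compressed of size $m$} if the images of the $x_i$ are given by programs with $m$ rules in total.
\end{defn}

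Sizes add under composition, up to a constant factor. Thus a word of length $m$ in generators of $\Out(F)$ gives a compressed automorphism of size $O(m)$, whose $k$-th power has size $O(km)$.

\begin{defn}
A {\em train track map} is a homotopy equivalence $f$ of a marked graph, with all valences at least three, which sends vertices to vertices and all of whose powers immerse every edge. The {\em Whitehead graph} at a vertex has the directions there as its vertices, two being joined if some $f^j(e)$ takes the corresponding turn. The map is {\em clean} if its transition matrix is primitive and its Whitehead graphs are connected. It is {\em compressed} if the images of edges, the marking and a homotopy inverse of the marking are given by compressed words.
\end{defn}

\begin{thm}\label{algtt}
Let $\Phi$ be a compressed automorphism of size $m$, with outer class $\phi$. For suitable constants $a,b$, the following procedure runs in polynomial time. It either fails or returns a compressed clean train track map for $\phi^k$, where $1\leq k=O(m)$. It does not fail if $\phi$ is fully irreducible.
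\begin{itemize}
\item Put $\mu=\max\{2,|\Phi(x_1)|,\dots,|\Phi(x_n)|\}$, $V=\mu^a$ and $N=\lceil b\log\mu\rceil$.
\item Label the petals of a rose by the reduced words $\Phi^N(x_i)$, simultaneously conjugated so that the first is cyclically reduced. Fold until the volume is $V$.
\item For each forest in the resulting graph, collapse it to obtain a graph $G$. Apply the modification of Definition~\ref{star} repeatedly, until a marked graph recurs. This gives a representative of a power of $\phi$.
\item Collapse its non-growing edges, and return it if it is a clean train track map.
\end{itemize}
\end{thm}

\begin{thm}\label{algirr}
The following procedure decides in polynomial time whether a compressed automorphism is fully irreducible.
\begin{itemize}
\item Run the procedure of Theorem~\ref{algtt}. If it fails, answer no.
\item Find the periodic indivisible Nielsen paths of the train track map.
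\item Answer yes exactly when every loop made of these paths vanishes in $H_1(F;\Z/2)$.
\end{itemize}
\end{thm}

\begin{thm}\label{algconj}
Let $\phi,\psi$ be compressed and fully irreducible. The following procedure runs in polynomial time. It returns a list of elements conjugating $\phi$ to $\psi$, which contains every such element up to right multiplication by a power of $\phi$.
\begin{itemize}
\item Find clean train track maps for $\phi^k$ and $\psi^k$, with the same $k$.
\item For each map, list the overlaps of leaves given by Lemma~\ref{overlaps}.
\item Match each overlap in the first list affinely with each overlap in the second. From each matching read off an endomorphism of $F$.
\item Keep those which are automorphisms and conjugate $\phi$ to $\psi$.
\end{itemize}
\end{thm}

These results give the first theorem of the introduction. The stretch factor is the $k$-th root of the Perron--Frobenius eigenvalue of the transition matrix. The centraliser is generated by $\phi$ and the list obtained for $\psi=\phi$.

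\section{Preliminaries and notation}

The letter $C$ denotes a constant depending only on $n$, whose value may change from line to line.

\subsection{Trees and displacements}

Unless we say otherwise, a {\em tree} is a simplicial metric tree with a free minimal isometric action of $F$. Vertices have valence at least three, except after an explicit subdivision, so there are at most $3n-3$ orbits of edges. We write $\vol(T)$ for the volume of $T/F$ and $\ell_T(g)$ for translation length. The minimal subtree of a non-trivial subgroup $A$ is $T_A$. The Cayley tree of the given basis is $R$, and $CV_n$ is the space of trees of volume one.

The group $\Out(F)$ acts on the left, by $\ell_{\phi T}(\phi g)=\ell_T(g)$. The number $\Lambda(S,T)=\sup_g\ell_T(g)/\ell_S(g)$ is the least Lipschitz constant of an equivariant map $S\to T$ \cite{FM0}. The displacement is $\lambda_\phi(T)=\Lambda(\phi T,T)$, so $\|\phi\|=\lambda_\phi(R)$.

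A {\em morphism} is an equivariant map which is isometric on the edges of some subdivision. It factors into folds, and the intermediate trees take all intermediate volumes. A {\em line} is a pair of distinct points of $\partial F$, and is realised in every tree. A set $P\subset\partial F$ {\em cuts} a line if it contains exactly one of its ends. The {\em hull} of $P$ in a tree is the union of the lines with both ends in $P$.

We use {\em bounded cancellation} in the form of \cite[Lemma 3.1]{BFH1}: a $K$-Lipschitz equivariant map $S\to T$ sends a segment, or a line, into the $K\vol(S)$-neighbourhood of the corresponding segment, or line, of $T$. In particular it sends the centre of a triple of ends to within $K\vol(S)$ of the centre of that triple in $T$. We also use the following fact. If the axes of $g$ and $g'$ share a segment of length $\ell_T(g)+\ell_T(g')$, then they coincide, because a commutator fixes a point.

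\subsection{Bridges}

An oriented non-degenerate segment $u\subset T$ determines clopen sets $u^-,u^+\subset\partial F$, consisting of the ends that lie beyond its two endpoints. The lines containing $u$ are those from $u^-$ to $u^+$.

\begin{defn}
If the hulls of $u^-$ and $u^+$ in a tree $Y$ are disjoint, the shortest segment $u_Y$ joining them is the {\em bridge} of $u$ in $Y$.
\end{defn}

A bridge is a non-trivial edge path, and lies on every line that contains $u$ in $T$. If $v\subset u$ and $v_Y$ exists, then $u_Y$ exists and contains $v_Y$.

\begin{lem}\label{bridge}
\begin{enumerate}[(a)]
\item Suppose that $u$ precedes $v$ on a line of $T$, with a vertex between them (possibly an endpoint of either). If $u_Y$ and $v_Y$ exist, they have disjoint interiors and $u_Y$ precedes $v_Y$.
\item Let $S\to T$ be a morphism and $|u|>2\vol(S)$. Then $u_S$ exists, and its image contains $u$ except for at most $\vol(S)$ at each end.
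\end{enumerate}
\end{lem}
\begin{proof}
(a) Take an end in a third direction at the given vertex. It belongs to $u^+\cap v^-$, so its projection to the line in $Y$ comes after $u_Y$ and before $v_Y$.

(b) By bounded cancellation, the images of the two hulls project into the initial and terminal subsegments of $u$ of length $\vol(S)$.
\end{proof}

\subsection{Train tracks and leaves}

\begin{nt}\label{ntt}
Let $f$ be a clean train track map for $\phi$, with eigenvalue $\lambda$. Let $X$ be the universal cover of its graph, with the eigenmetric of volume one. Put $X_j=\lambda^j\cdot\phi^jX$ for $j\in\Z$. Then $\vol(X_j)=\lambda^j$, and $f$ gives morphisms $X_{j+1}\to X_j$.

A {\em leaf} is a line of $X$ each of whose segments lies in a lift of some $f^j(e)$. The set of leaves is $\phi$-invariant, and the morphisms above are isometric on leaves. A {\em leaf segment} or {\em leaf turn} of any tree is a segment or turn of a leaf realised in that tree.

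We write $s\lesssim t$ for $s\leq\lambda^Ct$, and $s\asymp t$ for $s\lesssim t\lesssim s$.
\end{nt}

A {\em Nielsen path} is a path between fixed points of $f$ which is fixed up to homotopy relative to its endpoints. An indivisible one has the form $\bar\alpha\beta$, where all powers of $f$ immerse $\alpha$ and $\beta$, and $f(\alpha)=\gamma\alpha$, $f(\beta)=\gamma\beta$ for a non-trivial path $\gamma$ \cite{BH}. {\em Periodic} Nielsen paths are Nielsen paths of powers of $f$.

\section{Results needed from the literature}

\begin{thm}[\cite{BH,BFH1,BFH2}; see also \cite{Ka1,HM2}]\label{known}
Let $f$ be a clean train track map for $\phi$.
\begin{enumerate}[(a)]
\item If $A<F$ is finitely generated and of infinite index, then the leaf segments in $X_A$ have bounded length.
\item If the class of $g\neq1$ is not $\phi$-periodic, then the axis of $\phi^j(g)$ contains leaf segments whose lengths tend to infinity with $j$. If it is periodic, it is a concatenation of periodic indivisible Nielsen paths.
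\end{enumerate}
Now let $\phi$ be any fully irreducible automorphism.
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item It has a train track map with primitive matrix, and every such map is clean. Its periodic classes, if any, are powers of the boundary of a compact surface with connected boundary and fundamental group $F$. They vanish in $H_1(F;\Z/2)$ and lie in no proper free factor.
\item The leaves, and up to scale the $\mathbb R$-tree $T^+=\lim_{j\to-\infty}X_j$, do not depend on the choice of $f$ and do not change on passing to a positive power of $\phi$. The map $X\to T^+$ is isometric on leaves and satisfies bounded cancellation.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Lemmas 3.28 and 4.42, Proposition 3.29]{FH1}}]\label{rot}
There is $K$, depending only on $n$, such that for every clean train track map $f$ all periodic Nielsen paths are Nielsen paths of $f^K$.
\end{thm}

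\begin{thm}[\cite{HM1,AKB}]\label{asym}
For all $\alpha\in\Out(F)$ we have $\|\alpha^{-1}\|\leq C\|\alpha\|^C$.
\end{thm}

\begin{thm}[{\cite[Corollary 1.5]{JZ}}]\label{closure}
Let $H<F$ be finitely generated, and let $r(H)$ be the least rank of a subgroup containing $H$. Among the subgroups of rank $r(H)$ containing $H$ there is one, $\widehat H$, which contains all the others.
\end{thm}

\begin{thm}[See \cite{Loh,Sch,Lif}]\label{slp}
The following operations on compressed words take polynomial time: counting letters, extracting subwords, finding longest common prefixes, free and cyclic reduction, and counting and locating occurrences of one word in another. A program whose rules may also extract subwords can be converted to a straight-line program in polynomial time.
\end{thm}

These operations apply equally to edge paths in a graph. They allow us to find the centre of the three ends $g^{+\infty},g^{-\infty},h^{+\infty}$, for non-commuting compressed elements $g,h$: compare high powers, obtained by repeated squaring. In particular we can test whether a compressed automorphism is inner, since the only possible conjugating element is this centre for the images $g,h$ of $x_1,x_2$.

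The eigenmetric of a compressed train track map has lengths in $\Q(\lambda)$, a field of degree at most $3n-3$. Exact arithmetic and comparison of these lengths take polynomial time.

\section{Leaves and unfolding}

We keep Notation~\ref{ntt}.

\begin{lem}\label{leaves}
There are $\lambda_0>1$ and $C$ such that, for every clean train track map, $\lambda\geq\lambda_0$ and the following hold in $X$ with $L=\lambda^C$.
\begin{enumerate}[(a)]
\item Every edge has length at least $1/L$.
\item For $r\geq1$, every leaf segment of length $Lr$ contains a translate of every leaf segment of length $r$.
\item A leaf segment in the axis of $g\neq 1$ has length at most $L\,\ell_X(g)$.
\item Every non-empty proper clopen subset of $\partial F$ cuts some leaf.
\end{enumerate}
\end{lem}
\begin{proof}
The matrix of $f$ is primitive and has at most $3n-3$ rows, so its $p$-th power is positive for $p=9n^2$. Hence $\lambda^p|e|\geq1$ for every edge $e$. This gives (a), and also $\lambda^p\geq3$.

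(b) Let $\mathcal T_j$ be the set of turns taken by the $f^j$-images of edges. These sets increase, and $\mathcal T_{j+1}=\mathcal T_1\cup Df(\mathcal T_j)$. So they stabilise after boundedly many steps, and for a bounded $q$ each $f^q(e)$ takes every leaf turn. Choose $j\geq0$ with $\lambda^j\asymp r$ such that all edges of $X_j$ are longer than $r$. A leaf segment of length $r$ lies in the image of two consecutive edges of a leaf in $X_j$. So it has a translate in the image of each edge of $X_{j+q}$. Every leaf segment of length $2\lambda^{j+q}$ contains such an image.

(c) If (c) fails for a large $C$, then by (a) and (b) the axis contains a translate of every leaf segment of length $4\ell_X(g)$. Any leaf is then covered by segments of translates of the axis, with consecutive overlaps of length $2\ell_X(g)$. These translates coincide, so the leaf is an axis. This contradicts Theorem~\ref{known}(a).

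(d) Suppose that $P$ cuts no leaf, and colour a leaf according to whether its ends lie in $P$. The hulls of $P$ and of its complement have bounded intersection in $X$. So for large $j$ two leaves sharing an edge of $X_j$ have the same colour. The Whitehead graphs of $X_j$ are connected, so all leaves have the same colour. But the ends of leaves are dense in $\partial F$.
\end{proof}

Since $\lambda\geq\lambda_0$, the relation $\lesssim$ absorbs constant factors. By (d), in {\em every} tree each edge lies on a leaf, and the leaf turns at each vertex form a connected graph.

From here to the end of Section~\ref{sheight}, $\phi$ is fully irreducible.

\begin{defn}[Compare \cite{HM2}]
A {\em weak train track} is a tree with a morphism to some $X_k$ which is injective on every leaf.
\end{defn}

\begin{lem}\label{legal}
Let $p:S\to T$ be a morphism. Let $u\subset T$ be a segment containing a translate of every leaf segment of $T$ of length $7\vol(S)$, and suppose that $p$ is injective on $u_S$. Then $p$ is injective on every leaf, and $u_S$ contains a translate of every leaf segment of $S$ of length at most $\vol(S)$. The translate can be chosen with image in $u$.
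\end{lem}
\begin{proof}
Cover a leaf in $T$ by segments of length $7\vol(S)$, with consecutive overlaps of length $3\vol(S)$. By Lemma~\ref{bridge}(b), their bridges cover the leaf in $S$ and have non-degenerate consecutive overlaps. Each lies in a translate of $u_S$. So $p$ is locally injective on the leaf, hence injective.

Given a leaf segment $v\subset S$ of length at most $\vol(S)$, extend $p(v)$ along the leaf by $2\vol(S)$ at each end. The bridge of the extension contains $v$, and the extension has a translate in $u$.
\end{proof}

In particular, in a weak train track $S$, every leaf segment of length $7L\vol(S)$ crosses every orbit of edges.

The {\em support} in $T$ of a clopen set $P$ is the union of the edges that lie in the hulls of both $P$ and its complement $P^c$. It is empty or a finite subtree.

\begin{lem}[Unfolding]\label{unfold}
Let $e_0$ be an edge of a tree $Y$, let $P$ be the set of ends on one side of $e_0$, and let $A$ be a subgroup such that $Y_A$ contains no translate of $e_0$. Given a tree $T$ and $r\geq\vol(T)$, there is a morphism $S\to T$ such that:
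\begin{enumerate}[(a)]
\item it is injective on $S_A$ and on the support of $P$ in $S$;
\item $\vol(S)\leq2r$, and either $\vol(S)\geq r$ or the support of $P$ in $S$ is empty.
\end{enumerate}
\end{lem}
\begin{proof}
Subdivide $T$ so that no edge has both endpoints in one orbit. Suppose that the support is non-empty. Let $e$ be an edge of it, ending at an extremal vertex $x$, and let $H$ be the set of ends beyond $x$. For every other direction at $x$, the ends in that direction lie all in $P$ or all in $P^c$, and both cases occur. Split $x$ in two accordingly, and split $e$ into two edges $e^0,e^1$ of the same length as $e$, with a common initial vertex. The ends beyond them are $H^0=H\cap P^c$ and $H^1=H\cap P$. Doing this equivariantly gives a tree $T'$ and a morphism $T'\to T$ which folds only the translates of the turn $\{e^0,e^1\}$.

A line that takes this turn is cut by $P$. No line of $T'_A$ is cut by a translate of $P$, so $T'_A$ embeds in $T$.

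Let $Q$ be a translate of $P$, and suppose that $e^1$ lies in the support of $Q$. Then $P$ meets both $Q$ and $Q^c$. As $P$ and $Q$ come from edges of one tree, $P^c$ is contained in one of these sets, say in $Q$. So $H^0\subset Q$, and $e^0$ is not in the support of $Q$. Moreover $H^c$ meets $Q^c$, because $H^c\cup H^0$ does, and $H^c$ meets $P^c\subset Q$. So $e$ is in the support of $Q$ in $T$. The case of $e^0$ is symmetric. Therefore the support of $P$ in $T'$ embeds in its support in $T$.

Now repeat the operation. No new subdivision is needed, and each step adds to the volume the length of an edge of the subdivided $T$. Stop when the support is empty or the volume is at least $r$.
\end{proof}

\section{Thickness of weak train tracks}

This section is devoted to the following result.

\begin{thm}\label{thick}
If $S$ is a weak train track of a fully irreducible automorphism, then $\ell_S(g)\gtrsim\vol(S)$ for all $g\neq1$.
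\end{thm}

The strategy is as follows. A very short loop gives an element which almost fixes a point where leaves branch. There are boundedly many such points, so one of them is almost fixed by a lift of a power of $\phi$. The elements which almost fix it lie in subgroups of rank less than $n$. Theorem~\ref{closure} then gives an invariant subgroup of infinite index, which is impossible.

\subsection{Small and large lengths}

Suppose that the theorem is false. Then there are fully irreducible $\phi_i$, with stretch factors $\lambda_i$, and weak train tracks $S_i$ whose shortest loops have length $\e_i\leq\lambda_i^{-i}\vol(S_i)$. Fix a non-principal ultrafilter. For the rest of the section every object, including every element of $F$, is a sequence indexed by $i$, and every assertion holds for almost all $i$. We drop the index. ``Finitely many'' means a number independent of $i$.

After translating and rescaling, $S$ maps to $X=X_0$. All weak train tracks below map to $X$. A length is {\em small} if it is at most $\lambda^k\e$ for some $k$ independent of $i$, and {\em large} otherwise. Small lengths are closed under addition and under multiplication by $\lambda$. Constants are small, because $\e\geq1/L$, while $\vol(S)$ is large. Write $s\ll t$ if $\lambda^ks\leq t$ for each fixed $k$. If $t$ is large, then $\sqrt{t\e}$ is large and $\sqrt{t\e}\ll t$.

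The {\em thin part} of a tree is the union of its vertices and its small edges.

\begin{lem}\label{thin}
Let $Z$ be a weak train track of large volume.
\begin{enumerate}[(a)]
\item Leaf segments in the thin part of $Z$ are small.
\item Each component of the thin part of $Z/F$ has rank at most $n-2$, and any two components have total rank at most $n-1$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $v$ be the volume of the thin part of $Z/F$. Fold $Z$ towards $X$ until its volume is $v+2$. In the quotient of this weak train track, the image of the thin part misses a point. So leaf segments in the thin part are shorter than $7L(v+2)$.

(b) Otherwise there is a large edge of $Z$, of length $t$ say, such that collapsing the other orbits of edges gives a one-edge splitting $\Sigma$ whose vertex groups are carried by thin components. Fold $Z$ towards $X$ to obtain $Z'$, with large volume $\vol(Z')\ll t$. The minimal subtrees of the vertex groups still have small quotients, so they lie in the thin part of $Z'$, which is a proper subgraph. The vertex groups of a one-edge free splitting form a maximal proper free factor system, or consist of one factor of rank $n-1$, and in either case they determine the splitting. So $\Sigma$ is also a collapse of $Z'$.

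The maps $Z\to\Sigma$ and $Z\to Z'\to\Sigma$ are equivariant, hence at finite distance. So the asymptotic number of edges of $\Sigma$ crossed per unit length of a leaf can be computed in either tree. It is at most $1/t$ in $Z$, and at least $1/(7L\vol(Z'))$ in $Z'$. This is a contradiction.
\end{proof}

\subsection{Parallel leaves}

A {\em pointed leaf} $\xi$ is an oriented leaf of $X$ with a base point on it. It determines a base point in every weak train track. Let $\bar\xi$ be $\xi$ with the opposite orientation. Two pointed leaves are {\em parallel} if, in $X$, their base points are at small distance and their forward rays share a large segment. This is an equivalence relation. By Lemma~\ref{leaves}(c), $g\xi$ is parallel to $\xi$ only if $g=1$.

Two pointed leaves are {\em linked} if one is obtained from the other by finitely many reversals and replacements by a parallel pointed leaf. We consider the group
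$$N(\xi)=\{g:\ g\xi\text{ is linked to }\xi\}.$$
A lift of $f$ to $X$ is $\lambda$-Lipschitz and stretches leaves by $\lambda$, so it preserves both relations.

\begin{lem}\label{oneV}
Given finitely many pairs of parallel pointed leaves, there are a weak train track $Z$ of large volume and a distinguished pair, with base points $y,y'\in Z$, such that each of the given pairs satisfies one of the following.
\begin{enumerate}[(i)]
\item Its base points in $Z$ are at small distance from each other.
\item For some $g$, its base points in $Z$ are at small distance from $gy$ and $gy'$, and its pointed leaves are parallel to the $g$-translates of the distinguished ones.
\end{enumerate}
\end{lem}
\begin{proof}
Move the base points forward by small distances, so that the two base points of each pair coincide in $X$. Choose $j$ so that $\lambda^j$ is large, but $\lambda^j\ll t$ for the length $t$ of each of the common segments. Consider the weak train tracks $Z$ through which $X_j\to X$ factors. By Lemma~\ref{bridge}(b), the two forward rays of a pair meet in $Z$. So the segment $\rho$ between its base points consists of two leaf segments with the same image in $X$, joined at an {\em apex}. Their common length is the {\em depth} of $\rho$. By bounded cancellation it is at most $\vol(Z)$.

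Call a set of pairs {\em sufficient} for $Z$ if each given pair satisfies (i), or has its base points at small distance from those of a translate of a pair in the set. A sufficient set remains sufficient after folding. Choose $Z$ of large volume, and a sufficient set for it, with the least possible cardinality. It is enough to show that this cardinality is at most one. Indeed, the last assertion in (ii) then holds whenever (i) fails, because the forward rays follow $\rho$ up to its apex.

Suppose that the set contains two pairs, with segments $\rho,\rho'$ of depths $\eta,\eta'$. For $t\leq\eta$, let $Z^t$ be obtained by equivariantly folding the two sides of $\rho$, up to distance $t$ from the apex. This is a weak train track, and $\vol(Z^t)\geq\vol(Z)-t$. By minimality $\vol(Z^\eta)$ is small. So $\vol(Z)-\eta$ is small, and by symmetry so is $\vol(Z)-\eta'$. The depth of the second pair in $Z^\eta$ is small. After shortening both sides of $\rho'$ by a small amount, we may therefore assume that its endpoints $z,z'$ are identified in $Z^\eta$.

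Hence there are distinct points $z=z_0,z_1,\dots,z_r=z'$ such that each $[z_{s-1},z_s]$ is a subsegment of a translate $g_s\rho$, centred at its apex. Here $r$ may depend on $i$. We call these segments {\em steps}. All the $z_s$ have the same image $p\in X$. Put $\delta=\eta/(4L)$, which is large, and call a step {\em long} if its half-length exceeds $\eta-\delta$.

We claim that a point $q$ of a step, whose image is at distance more than $\eta-\delta$ from $p$, lies on no other step. Suppose that it lies on steps $s$ and $s'$. Both are long. Let $v\subset X$ be the image of $\rho$, oriented towards the image of the apex. Then $g_sv$ and $g_{s'}v$ both contain the oriented segment from $p$ to the image of $q$, and the positions of this segment in them differ by less than $\delta$. Its length is more than $\eta/2>L\delta$. By Lemma~\ref{leaves}(c), $g_s=g_{s'}$. The two steps then have the same endpoints, so $s=s'$. This proves the claim.

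So the concatenation of the steps passes exactly once through each point near the apex of a long step, on either side of the apex. That apex therefore lies in the interior of $[z,z']=\rho'$, at a point where $\rho'\to X$ is not locally injective. It is thus the apex of $\rho'$. As the action is free, there is at most one long step, and its half-length is $\eta'$.

In $Z^{\eta-\delta}$ the endpoints of every other step are identified. So $z$ and $z'$ either coincide there, or are at small distance from the endpoints of a translate of $\rho$. The second pair can thus be removed from the sufficient set. Since $\vol(Z^{\eta-\delta})\geq\delta$ is large, this contradicts minimality.
\end{proof}

\begin{lem}\label{rank}
Any finitely many elements of $N(\xi)$ lie in a subgroup of $F$ of rank less than $n$.
\end{lem}
\begin{proof}
For each of the given elements $g$, choose a chain linking $\xi$ to $g\xi$. Apply Lemma~\ref{oneV} to all the parallel pairs in these chains. Let $Z^0$ be a neighbourhood of the union of the thin part with the orbits of $y$, $y'$ and the base point of $\xi$. We take its radius small, but greater than the sum of all the small distances given by the lemma. Attach a new edge from $gy$ to $gy'$ for each $g\in F$, obtaining a graph $\Omega$ with a free action of $F$.

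All base points in the chains lie in one component of $\Omega$, so the given elements stabilise that component. Its stabiliser is a quotient of the fundamental group of a component of $\Omega/F$. Each component of $Z^0/F$ is an interval or retracts by deformation to a thin component, and $\Omega/F$ has just one more edge. By Lemma~\ref{thin}(b), its components have rank at most $n-1$.
\end{proof}

\begin{lem}\label{few}
There are at most $6n$ orbits of linked classes of pointed leaves $\xi$ with $N(\xi)\neq1$.
\end{lem}
\begin{proof}
Such a class contains a parallel pair $\zeta,\zeta'$ for which $\bar\zeta,\bar\zeta'$ are not parallel. Otherwise it would consist of two parallelism classes, on which the non-trivial torsion-free group $N(\xi)$ would act freely.

Given $6n+1$ classes, choose such a pair in each and apply Lemma~\ref{oneV}. The pairs of type (ii) lie in one orbit of classes. Consider a pair of type (i). Its base points are at small distance from a vertex of $Z$, since otherwise both leaves would follow one edge for a large distance in both directions. By Lemma~\ref{thin}(a), moving the base point of $\zeta$ by a small distance brings it to the start of a large edge. All leaves pointed at the start of a given oriented large edge, and running along it, are parallel. There are at most $6n-6$ orbits of oriented edges, so two of the given classes are in the same orbit.
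\end{proof}

\subsection{End of the proof of Theorem~\ref{thick}}

The shortest loop of $S$ is small. So some component $K$ of the thin part of $S$ has a non-trivial stabiliser $A$, which is a proper free factor. Form a graph whose vertices are the large edges leaving $K$, two being joined if some leaf crosses both. It has infinitely many vertices, in at most $6n$ orbits under $A$. Every leaf that meets $K$ enters and exits along large edges. So if this graph had a finite component, the ends beyond the corresponding edges would form a clopen set contradicting Lemma~\ref{leaves}(d).

Hence there is a path of length at most $12n$ in this graph from some vertex $E$ to $bE$, where $1\neq b\in A$. Let $\xi$ be a leaf pointed at the start of $E$ and running along it. Leaves cross $K$ in small length, so the path shows that $b\in N(\xi)$.

Apply Lemma~\ref{few} to the images of $\xi$ under the powers of a lift of $f$. After replacing $\xi$ and $b$ by suitable images, we find a lift of a positive power of $f$ which sends $\xi$ to a linked pointed leaf. Let $\Phi$ be the corresponding automorphism of $F$. Then $\Phi(N(\xi))\subset N(\xi)$.

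Put $H_j=\langle b,\Phi b,\dots,\Phi^jb\rangle$. By Lemma~\ref{rank},
$$1\leq r(H_0)\leq\dots\leq r(H_{n-1})\leq n-1,$$
so $r(H_j)=r(H_{j+1})$ for some $j$. By Theorem~\ref{closure}, $\widehat H_{j+1}\subset\widehat H_j$. Then $\widehat H_j$ contains $H_{j+1}$, so the two are equal. The same argument applies to $\Phi(H_j)\subset H_{j+1}$. Therefore $\Phi(\widehat H_j)=\widehat H_j$.

This subgroup has rank less than $n$, hence infinite index, and it contains all the $\Phi$-iterates of $b$. Since $b$ lies in a proper free factor, its class is not periodic. This contradicts parts (a) and (b) of Theorem~\ref{known}.\qed

\section{Heights, level sets and short conjugators}\label{sheight}

Let $A$ be a non-trivial proper free factor. Let $h_k(A)$ be the supremum of the lengths of leaf segments in the minimal subtree of $A$ in $X_k$. For $k'<k$, bounded cancellation and Lemma~\ref{bridge}(b) give $|h_k(A)-h_{k'}(A)|\leq2\lambda^k$.

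\begin{defn}
The {\em height} of $A$ is $h(A)=\lim_{k\to-\infty}h_k(A)$. For a primitive element $z$ we write $h(z)=h(\langle z\rangle)$.
\end{defn}

By Theorem~\ref{known} the height is positive and finite. It satisfies $|h(A)-h_k(A)|\leq2\lambda^k$ and $h(\phi A)=\lambda h(A)$.

\begin{prop}\label{height}
If $A'<A$ are non-trivial proper free factors, then $h(A')\asymp h(A)$.
\end{prop}
\begin{proof}
Clearly $h(A')\leq h(A)$. Take $k$ very negative, and a leaf segment $u$ of length $h(A)/2$ in the minimal subtree of $A$ in $X_k$. Choose a rose in which $A$ is a subrose, and let $e_0$ cover one of the other petals. Apply Lemma~\ref{unfold} with $T=X_k$ and $r=|u|/(14L)$. The bridge $u_S$ lies in $S_A$, so it embeds in $X_k$. By Lemmas~\ref{leaves}(b) and~\ref{legal}, $S$ is a weak train track and $S_A$ contains a translate of every leaf turn.

Suppose that the support of $P$ in $S$ is empty. Then there is a vertex each of whose directions has all its ends in $P$ or all in $P^c$. A leaf cut by $P$ takes a turn between the two kinds of direction. So some line of $S_A$ is cut by a translate of $P$, which is impossible.

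Thus $\vol(S)\geq r$. By Theorem~\ref{thick}, $S_{A'}$ contains an edge of length $\gtrsim r$. This edge is a leaf segment, and $S_{A'}$ embeds in $X_k$. So $h_k(A')\gtrsim h(A)$, and we let $k\to-\infty$.
\end{proof}

For a tree $Y$, let $h(Y)$ be the greatest height of a free factor carried by a proper subgraph of $Y/F$. The inclusion graph of free factors is connected for $n\geq3$, and there are finitely many graphs of rank $n$. So any two of these factors are joined by a bounded chain of inclusions, and each has height $\asymp h(Y)$. For the same reason, $h(Y')\asymp h(Y)$ if $Y'$ collapses onto $Y$.

\begin{prop}\label{exist}
There is $C$ such that every leaf segment $u\subset X_k$ with $|u|\geq\lambda^C\max\{\lambda^k,h(Y)\}$ has a bridge in $Y$.
\end{prop}
\begin{proof}
Suppose that the hulls of $u^-$ and $u^+$ share a vertex of $Y$. Each of the two sets has ends in two different directions there. Divide the directions into two classes so that both of these pairs are separated. This division is given by an edge $e_0$ of $Y$, or of a tree collapsing onto $Y$. The corresponding set $P$ and its complement both meet each of $u^-$ and $u^+$. Let $A$ be a non-trivial stabiliser of a component of the complement of the orbit of $e_0$. Then $h(A)\asymp h(Y)$.

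Apply Lemma~\ref{unfold} with $T=X_k$ and $r=|u|/(14L)$. The bridge $u_S$ lies in the support of $P$. So $\vol(S)\geq r$, and $u_S$ embeds in $X_k$. As in the previous proof, $S$ is a weak train track and $h_k(A)\gtrsim r$. Hence $|u|\lesssim h(Y)+\lambda^k$.
\end{proof}

Fix a large integer $C_0$, and call $j$ {\em admissible} for $Y$ if $\lambda^{j-C_0}\geq h(Y)$. By Proposition~\ref{exist}, the image in $X_{j-C_0}$ of each edge $e$ of $X_j$ then has a bridge in $Y$. Choose equivariantly a vertex $m_Y(e)$ of this bridge, the {\em mark} of $e$. By Lemma~\ref{bridge}(a), the marks of the edges of a leaf lie on that leaf in $Y$, in weakly increasing order. Let $D=D_j(Y)$ be the greatest distance between the marks of two consecutive edges of a leaf.

\begin{lem}\label{marks}
Let $j$ be admissible for $Y$.
\begin{enumerate}[(a)]
\item $\vol(Y)\leq3nD$.
\item There is an equivariant map $X_j\to Y$, with Lipschitz constant $\lesssim D/\lambda^j$, sending the midpoint of each edge to its mark.
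\item If two edges are $M$ places apart on a leaf of $X_j$, the distance between their marks is at most $MD$ and at least $\lfloor M/\lambda^C\rfloor D$.
\item If $z$ is primitive and $h(z)\geq\lambda^{j+C}$, then $\ell_Y(z)\gtrsim D\,h(z)/\lambda^j$.
\end{enumerate}
\end{lem}
\begin{proof}
Every edge of $Y$ lies on a leaf, between two consecutive marks. This gives (a). The Whitehead graphs of $X_j$ are connected, so the marks of the edges at one vertex are within $6nD$ of each other. Sending each vertex to one of these marks gives (b), by Lemma~\ref{leaves}(a). Part (c) follows from Lemma~\ref{leaves}(b), applied to a pair of edges realising $D$.

For (d), the axis of $z$ in $X_{j-C_0}$ contains a leaf segment of length $h(z)/2$. By Lemma~\ref{leaves}(c), some fundamental domain of the axis contains the images of $M\gtrsim h(z)/\lambda^j$ consecutive edges of a leaf of $X_j$. By Lemma~\ref{bridge}(a), their marks lie in one fundamental domain of the axis of $z$ in $Y$. Now use (c).
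\end{proof}

\begin{thm}[Level sets]\label{level}
Let $Y\in CV_n$, let $\mu\geq\lambda_\phi(Y)$, and let $j$ be the least admissible integer for $Y$. Then $D_j(Y)\leq\mu^C$ and $\Lambda(\phi^jX,Y)\leq\mu^C$.
\end{thm}
\begin{proof}
Let $c$ be an embedded loop of $Y/F$. Then $h(c)\asymp\lambda^j$, so Lemma~\ref{marks}(d) applies to $\phi^Kc$ for a bounded $K$. It gives
$$D_j(Y)\lesssim\ell_Y(\phi^Kc)\leq\mu^K.$$
By Lemma~\ref{marks}(b), $\Lambda(\phi^jX,Y)=\lambda^j\Lambda(X_j,Y)\lesssim D_j(Y)$. Finally, $\lambda\leq\mu$.
\end{proof}

\begin{cor}[Short conjugators]\label{short}
Let $\psi$ be conjugate to $\phi$, and let $\mu\geq\max\{\|\phi\|,\|\psi\|\}$. Then $\psi=\theta\phi\theta^{-1}$ for some $\theta$ with $\|\theta\|\leq\mu^C$. Moreover, if $j$ is the least admissible integer for $R$, then $\Lambda(R,\phi^jX)\leq\mu^C$.
\end{cor}
\begin{proof}
Collapse a maximal subtree of $\phi^jX/F$ and give the remaining edges length one. This gives a tree $\alpha R$, for some $\alpha\in\Out(F)$. By Lemma~\ref{leaves}(a), the values of $\Lambda$ between $\alpha R$ and $\phi^jX$, in both directions, are $\lesssim1$. By Theorem~\ref{level}, $\|\alpha\|=\Lambda(\alpha R,R)\leq\mu^C$. By Theorem~\ref{asym}, $\Lambda(R,\alpha R)=\|\alpha^{-1}\|\leq\mu^C$. This gives the last claim.

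Let $\theta$ be any conjugator. Then $\lambda_\phi(\theta^{-1}R)=\|\psi\|$. Multiplying $\theta$ on the right by a power of $\phi$, we may assume that $j$ is also the least admissible integer for $\theta^{-1}R$. Then $\|\theta\alpha\|=\Lambda(\alpha R,\theta^{-1}R)\leq\mu^C$, and $\|\theta\|\leq\|\theta\alpha\|\,\|\alpha^{-1}\|$.
\end{proof}

\section{Folding compressed graphs}\label{sfold}

In this section $\Gamma$ is a finite graph, subdivided into unit edges which are labelled by the letters $x_i^{\pm1}$. We assume that the resulting map to $R/F$ is a homotopy equivalence. Every Stallings fold of $\Gamma$ is then a homotopy equivalence, and lowers the volume by one.

All graphs and subgraphs in the computations will consist of a bounded number of {\em arcs}, each labelled by a reduced compressed word. A point is specified by an arc and a position in it. A path is specified by its endpoints and by the compressed sequence of midpoints of arcs that it crosses.

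\begin{lem}\label{unique}
Let $\Delta\subset\Gamma$ be a subgraph which immerses in $R/F$. A reduced word of length greater than $2\vol(\Delta)$ labels at most one path in $\Delta$.
\end{lem}
\begin{proof}
We use induction on $\vol(\Gamma)$. The claim is clear if $\Gamma=R/F$. Otherwise perform one fold. It identifies no two edges of $\Delta$. Let $\Delta'$ be the image of $\Delta$, and fold inside $\Delta'$ until its image $\Delta''$ immerses. By induction, two paths with the given label have the same image in $\Delta''$.

The map $\Delta'\to\Delta''$ is a homotopy equivalence made of at most $\vol(\Delta)$ unit folds. So the two paths lift to segments $[x,y]$ and $[x',y']$, in the universal cover of a component of $\Delta'$, which have the same image in the universal cover of the corresponding component of $\Delta''$. By bounded cancellation, $[x,x']$ and $[y,y']$ map within $\vol(\Delta)$ of the respective ends of that image. Hence the middle of $[x,y]$ lies on $[x',y']$. The two paths therefore cross the same edge of $\Delta$ at the same time. Since $\Delta$ immerses, they are equal.
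\end{proof}

\begin{lem}[Reading]\label{read}
Let $\Delta$ be as above, with a bounded number of arcs. Given a vertex of $\Delta$ and a reduced compressed word $w$, one can find in polynomial time the longest path in $\Delta$ which starts at that vertex and is labelled by a prefix of $w$.
\end{lem}
\begin{proof}
We use induction on the number $k$ of arcs. Let $E$ be a longest arc. Suppose first that $|w|\leq2\vol(\Delta)\leq2k|E|$. Then the path enters $E$ at most $2k+2$ times. Inside $E$ we follow it by computing a common prefix. Outside $E$ we apply the inductive hypothesis to $\Delta\setminus E$ and a suffix of $w$.

In general, call a symbol of the program for $w$ {\em long} if its word is longer than $2\vol(\Delta)$. Process the program recursively from left to right. Read short symbols as above, and expand long symbols into their two factors. When a long symbol has been read completely, record its path. If it is met again at the same starting point, use the record. If it is met at a different starting point, then by Lemma~\ref{unique} the reading ends inside this occurrence. So each long symbol is expanded at most twice, and the number of readings of short symbols is linear in the size of the program. The records form a program for the path.
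\end{proof}

\begin{prop}\label{fold}
Let $\Gamma$ be a rose whose petals are labelled by reduced compressed words forming a basis of $F$, and let $V$ be an integer with $n\leq V\leq\vol(\Gamma)$. In polynomial time one can find a graph of volume $V$ obtained from $\Gamma$ by folds, and a compressed homotopy inverse of its map to $R/F$. In particular, compressed automorphisms can be inverted in polynomial time.
\end{prop}
\begin{proof}
We use two kinds of {\em move}. The first folds an initial part of an arc along a path in an immersed subgraph not containing that arc, using Lemma~\ref{read}. The second folds the two ends of an arc together.

We describe, by induction on rank, how to fold a connected subgraph $\Delta$ until it immerses. If $\Delta$ is contractible, or if its core immerses, add the remaining arcs one at a time, moving outwards and using the first move. Otherwise let $K$ be the core and $E$ a longest arc of $K$. The components of $K\setminus E$ have smaller rank, so we can fold them until they immerse. Then fold $E$ along them as far as possible, first from one end and then from the other.

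If part of $E$ remains, fold its two ends together as far as possible. The image of $K$ now immerses. If nothing remains, the image of $K$ has volume at most $\vol(K)-|E|$. In that case the volume of the core has dropped by a definite factor, and we start again. So there are $O(\log\vol(\Gamma))$ rounds at each level of the recursion, and the whole of $\Gamma$ is folded to $R/F$ in $O((\log\vol(\Gamma))^n)$ moves.

Folding a graph preserves its rank. A vertex at which all directions have the same label can only be the image of an endpoint of an original arc. Since the recursion has depth at most $n$, all the graphs that occur have boundedly many arcs. Each move forms boundedly many new labels, by cutting and concatenating old ones. So all labels have programs of polynomial size, by the last statement of Theorem~\ref{slp}.

Each move is a sequence of unit folds, and can be interrupted when the volume is $V$. Each move also has an explicit homotopy inverse. For the first kind, if the arc $E=E_1E_2$ is folded by identifying $E_1$ with a path $\gamma$, the inverse sends $E_2$ to $\bar\gamma E$. If $E_2$ is trivial, we regard it as an edge which is then collapsed. The second kind is inverted by paths of bounded combinatorial length. Composing the inverses of the moves after the interruption gives the required map.
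\end{proof}

\section{Finding a train track: proof of Theorem~\ref{algtt}}\label{stt}

Assume that $\phi$ is fully irreducible, and keep Notation~\ref{ntt}. The trees $X_j$ are used only in the proof of correctness. Replacing $X$ by some $\phi^jX$, we may assume that $0$ is the least admissible integer for $R$. By Theorem~\ref{level} and Corollary~\ref{short},
\begin{equation}\label{near}
h(x_1)\asymp1,\qquad 1\leq D_0(R)\leq\mu^C,\qquad\Lambda(X,R)\leq\mu^C,\qquad\Lambda(R,X)\leq\mu^C.
\end{equation}
We choose three large integers, first $c$, then $a$, then $b$. The constants $C$ below do not depend on them. Since $\lambda\geq\lambda_0$, the choice of $b$ ensures that $\lambda^N\geq\lambda^CV$ for each $C$ that we need.

Put $z=\phi^N(x_1)$, so that $h(z)\asymp\lambda^N$. By Lemma~\ref{marks}(d), $\ell_R(z)\geq V$. So Proposition~\ref{fold} applies to the rose of Theorem~\ref{algtt}. Let $S$ be the universal cover of the resulting graph of volume $V$. The first petal is cyclically reduced, so $S$ is minimal and the morphism $S\to R$ is injective on the axis of $z$.

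\begin{lem}\label{S}
The morphism $S\to R$ is injective on leaves. Every loop of $S/F$ has length at least $V/\mu^C$, and $h(S)\lesssim V$.
\end{lem}
\begin{proof}
By Lemma~\ref{marks}(c), a leaf segment of $R$ of length $7V$ lies between the marks of the first and last edges of a leaf segment of $X$ of length $\lesssim V$. By Lemma~\ref{leaves}(b), the axis of $z$ in $X_{-C_0}$ contains a translate of the image of the latter. So the axis of $z$ in $R$ contains a translate of the former. Lemma~\ref{legal} gives the first claim.

Let $j$ be the least admissible integer for $S$. We claim that $\lambda^j\geq V/\mu^C$. This is clear if $h(z)\lesssim\lambda^j$. Otherwise parts (a) and (d) of Lemma~\ref{marks}, together with~\eqref{near}, give
$$V\lambda^{N-j}\lesssim\ell_S(z)=\ell_R(z)\leq\Lambda(X,R)\,\lambda^N\ell_X(x_1)\leq\mu^C\lambda^N,$$
which proves the claim. An embedded loop $\gamma$ of $S/F$ has $h(\gamma)\asymp h(S)\asymp\lambda^j$. By Lemma~\ref{marks}(d) applied to $R$,
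$$\lambda^j\lesssim\ell_R(\gamma)\leq\ell_S(\gamma)\leq V.$$
The remaining assertions follow.
\end{proof}

There are fewer than $3n$ orbits of edges. So there is $s\in\{1,\mu^c,\dots,\mu^{3nc}\}$ such that every edge of $S$ has length at most $s$ or at least $\mu^cs$. By Lemma~\ref{S} and the choice of $a$, the edges of length at most $s$ form a forest in $S/F$. Collapse them to obtain a tree $G$. For each vertex $v$ of $G$, choose equivariantly a vertex of $S$ in its preimage, and let $p(v)$ be the image of that vertex in $R$.

\begin{defn}\label{star}
Let $Y$ be a tree whose edges have length one. Let $q:R\to Y$ be the equivariant map which is linear on edges and sends the base vertex to the centre of $x_1^{+\infty},x_1^{-\infty},x_2^{+\infty}$. For each edge $E=[v,v']$ of $G$, choose equivariantly a vertex $y(E)$ nearest to the midpoint of $[qp(v),qp(v')]$. Let $Y^v$ be a copy of the convex hull of the points $y(E)$, for $E$ incident to $v$. We define $G[Y]$ by gluing $Y^v$ to $Y^{v'}$ at the point $y(E)$, for each edge $E=[v,v']$.
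\end{defn}

There is an obvious morphism $G[Y]\to Y$, which sends vertices to vertices. If we insert an edge at each gluing, we obtain a tree which collapses onto both $G$ and $G[Y]$. So, ignoring the metric, there are boundedly many possibilities for $G[Y]$, and $h(G[Y])\asymp h(S)$.

\begin{lem}\label{starlegal}
If $h(Y)\leq h(R)$, then $G[Y]$ is minimal and $G[Y]\to Y$ is injective on leaves.
\end{lem}
\begin{proof}
The integer $0$ is admissible for $Y$. Put $D=D_0(Y)\geq1$. By bounded cancellation, $q$ has Lipschitz constant at most $C\Lambda(R,Y)$. By~\eqref{near} and Lemma~\ref{marks}(b), this is at most $\mu^CD$. The marks give two $\mu^CD$-Lipschitz maps $X\to Y$, one directly and one through $q$. Each sends the centre of a triple of ends to within $\mu^CD$ of the corresponding centre. So
$$d\big(q\,m_R(e),m_Y(e)\big)\leq\mu^CD$$
for every edge $e$ of $X$.

Let $(v_i)$ be the successive vertices of a leaf in $G$. By Lemma~\ref{S}, the points $p(v_i)$ are within $3ns$ of points which occur in order on the leaf in $R$, at least $\mu^cs$ apart. So $p(v_i)$ is within $\mu^Cs$ of $m_R(e_i)$, where the edges $e_i$ occur in order on the leaf in $X$, at least $\mu^{c-C}s$ places apart. It follows that $qp(v_i)$ is within $\eta=\mu^CsD$ of $m_Y(e_i)$. By Lemma~\ref{marks}(c) and the choice of $c$, these marks are at least $10\eta$ apart.

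Therefore $y([v_i,v_{i+1}])$ lies on the leaf in $Y$, strictly between $m_Y(e_i)$ and $m_Y(e_{i+1})$. The leaf in $G[Y]$ is the concatenation of the segments between these points, so it embeds in $Y$. Each edge of $Y^v$ separates two of the points $y(E)$. Since the leaf turns at $v$ form a connected graph, that edge lies on a leaf. So $G[Y]$ is minimal.
\end{proof}

Put $Y_0=G$ and $Y_{i+1}=G[\phi^{-N}Y_i]$, resetting all edge lengths to one at each stage. We have $h(\phi^{-N}Y_i)\lesssim\lambda^{-N}V$, so Lemma~\ref{starlegal} applies at each stage. After boundedly many stages we find $i<i'$ such that $Y_i$ and $Y_{i'}$ are obtained from $G$ by the same blow-up and collapse. Composing the intervening maps gives a self-map of $Y_i/F$ representing $\phi^k$, where $k=N(i'-i)=O(m)$. It sends vertices to vertices, and its lifts send leaves injectively onto leaves. Every edge lies on a leaf, so it is a train track map.

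The edges whose iterated images have bounded length form an invariant subgraph. This is a forest, since an embedded loop in it would be a periodic primitive class. Collapse it. The induced map is still injective on leaves, and now all edges grow. So a proper subgraph with an edge, invariant under some power, would carry a periodic proper free factor. Hence the transition matrix is primitive, and the map is clean by Theorem~\ref{known}(c).

Apart from Proposition~\ref{fold}, the construction uses a bounded number of the operations of Theorem~\ref{slp}, applied to programs of polynomial size. There are boundedly many forests to try. On an arbitrary input we run the same steps, and abandon any attempt in which a step cannot be performed. Whether the final map is a clean train track map can be read from its transition matrix, its action on directions, and the turns taken by the images of edges. This proves Theorem~\ref{algtt}.\qed

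\section{Applications: proofs of Theorems~\ref{algirr} and~\ref{algconj}}\label{sappl}

From now on, Notation~\ref{ntt} refers to a compressed clean train track map $f$ that has been computed. Then $\log\lambda$ is polynomial in the size of the input.

\subsection{Listing overlaps}

\begin{defn}
Let $b\geq1$. A segment $u\subset X$ is {\em $b$-rigid} if $5b\leq|u|\leq100b$ and the segment obtained by removing length $b$ from each end of $u$ lies in the axis of no element of translation length at most $b/2$.
\end{defn}

\begin{lem}\label{overlaps}
In time polynomial in $\log b$ and the size of $f$, one can list ordered pairs of overlapping leaf segments of $X$ with the following property. If two leaves $l,l'$ share a $b$-rigid segment $u$, then some listed pair has a translate $(\sigma,\sigma')$ with $\sigma\subset l$ and $\sigma'\subset l'$, both extending at least $100b$ beyond each end of $u$.
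\end{lem}
\begin{proof}
By Lemma~\ref{leaves}(b), we can compute a program for a path $f^j(e)$ and its reverse which together contain all oriented leaf segments of length $1000b$, projected to $X/F$. For each rule that multiplies two symbols, take the part of the resulting path within $1000b$ of the junction, and call it a {\em window}. A subword with at least two letters occurs across the junction of some rule. So the $300b$-neighbourhoods of $u$ in $l$ and in $l'$ each occur in a window.

A {\em block} is a subpath of a window, of length $2b$, whose endpoints are at distances from the junction that are multiples of $b$. Consider the blocks of the first window which lie in the occurrence of $u$. They cover $u$ except for at most $b$ at each end, and consecutive ones overlap in length $b$. If each lay in the axis of an element of translation length at most $b/2$, these axes would coincide, contrary to rigidity. So one block lies in no such axis. Any two of its occurrences are more than $b/2$ apart, so it occurs at most $5000$ times in the second window.

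The list is therefore made as follows. Consider each ordered pair of windows, and each block of the first which occurs at most $5000$ times in the second. For each occurrence, lift the two windows to $X$ so that the two copies of the block coincide. Record the parts of the lifts within $200b$ of the block.
\end{proof}

We apply the lemma to all powers of two $b\leq\lambda^C$, for a suitable $C$. There are polynomially many of them, and we call the union of the resulting lists the {\em overlap list} of $f$.

\subsection{Detecting full irreducibility}

\begin{lem}\label{nielsen}
The periodic indivisible Nielsen paths of a compressed clean train track map can be found in polynomial time.
\end{lem}
\begin{proof}
By Theorem~\ref{rot}, after passing to a bounded power we may assume that all periodic Nielsen paths and all periodic directions at vertices are fixed. Let $\bar\alpha\beta$ be an indivisible Nielsen path, with $f(\alpha)=\gamma\alpha$ and $f(\beta)=\gamma\beta$. Lift it to $X$, and lift $f$ so as to fix its endpoints. By bounded cancellation, $|\alpha|=|\beta|\leq1$.

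The direction of $\alpha$ at its fixed endpoint is fixed. Iterating a leaf turn which contains this direction, we reach a fixed leaf turn. Iterating a neighbourhood of that turn gives an invariant leaf $l\supset\alpha$. Likewise there is an invariant leaf $l'\supset\beta$. Their intersection is a ray beginning with $\bar\gamma$, which we parametrise by arc length.

Suppose that the initial segment of length $10b$ of this ray fails to be $b$-rigid for each of $b=1,2,4,\dots,b_1$. Then each interval $[b,9b]$ lies in the axis of an element of translation length at most $b/2$. Consecutive axes coincide, so $b_1\leq L$ by Lemma~\ref{leaves}(c). Hence the overlap list contains a pair of segments of $l$ and $l'$, which continue from the point where they separate along edge paths $\hat\alpha\supset\alpha$ and $\hat\beta\supset\beta$. As $l$ and $l'$ are invariant,
\begin{equation}\label{test}
\gamma\hat\alpha\text{ is a prefix of }f(\hat\alpha),\qquad\gamma\hat\beta\text{ is a prefix of }f(\hat\beta),
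\end{equation}
and $\gamma$ is the longest common prefix of $f(\hat\alpha)$ and $f(\hat\beta)$.

Conversely, for each listed pair and each point where its segments separate, take the maximal edge paths $\hat\alpha,\hat\beta$ along which they continue. Compute the longest common prefix $\gamma$ of their images. If $\gamma$ is non-trivial and~\eqref{test} holds, then the initial segments of $\hat\alpha$ and $\hat\beta$ of length $|\gamma|/(\lambda-1)$ form a Nielsen path. This finds all the indivisible ones.
\end{proof}

\noindent{\em Proof of Theorem~\ref{algirr}.}
By Theorem~\ref{algtt}, we may assume that we have a clean train track map for a power of $\phi$. If $\phi$ is fully irreducible, then every periodic class vanishes in $H_1(F;\Z/2)$, by Theorem~\ref{known}(c). If it is not, take a primitive element $g$ in a periodic proper free factor. By Theorem~\ref{known}(a), the axes of the iterates of $g$ contain only leaf segments of bounded length. So $g$ is periodic, by Theorem~\ref{known}(b), and it is non-zero in $H_1(F;\Z/2)$.

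The periodic classes are exactly the loops made of periodic indivisible Nielsen paths, so the stated criterion is correct. To test it, form the graph whose edges are the paths found in Lemma~\ref{nielsen} and whose vertices are their endpoints in $X/F$. Then count edges modulo two along a basis of its cycles.\qed

\subsection{The conjugacy problem}

\begin{lem}\label{anchor}
Let $f$ represent a fully irreducible automorphism, and let $r\geq1000$. There are two leaves whose intersection in $X$ is a segment $U$ with $r\leq|U|\lesssim r$, such that the middle half of $U$ lies in the axis of no element of translation length at most $|U|/50$.
\end{lem}
\begin{proof}
A leaf $l$ shares an edge with $gl$ for infinitely many $g$. By Lemma~\ref{leaves}(c) the ends of $l$ have trivial stabilisers, so only finitely many of these translates share an end with $l$. Hence some two leaves meet in $T^+$ in a compact non-degenerate segment. Applying a positive or negative power of the automorphism multiplies its length by a power of $\lambda$. By bounded cancellation, a long intersection in $T^+$ exceeds the intersection in $X$ by at most $1$ at each end. So there are leaves $l,l'$ whose intersection $U$ in $X$ satisfies $Lr\leq|U|\lesssim r$.

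Suppose that the middle half of $U$ lies in the axis of $g$, with $t=\ell_X(g)\leq|U|/50$. We may assume that $g$ is not a proper power. By Lemma~\ref{leaves}(c), $t\geq r/2$, and $l$ meets the axis in a compact segment, of length at least $25t$. For a suitable $i>0$, the intersection $l\cap g^il$ is a segment of the axis with length between $10t$ and $11t$. Its middle half has length at least $5t$, so it lies in the axis of no element of translation length less than $t$. This intersection has the required properties.
\end{proof}

\noindent{\em Proof of Theorem~\ref{algconj}.}
By Theorem~\ref{algtt}, and after taking further powers, we have compressed clean train track maps $f$ for $\phi^k$ and $f'$ for $\psi^k$, with $k$ polynomially bounded. Let $X$ and $X'$ be their trees. If the eigenvalues differ there is no conjugator, so assume that both equal $\lambda$. Let $\theta$ be a conjugator. We show how to compute $\theta$, up to a power of $\phi$, from one entry of each overlap list and a choice of orientation.

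\smallskip
{\em Normalisation.} The tree $X''=\theta^{-1}X'$ carries a clean train track map for $\phi^k$. By Theorem~\ref{known}(d), we may rescale it so that $X$ and $X''$ both map to $T^+$ isometrically on leaves. The two images of a leaf are lines at finite Hausdorff distance, so they coincide. This identifies each leaf in $X$ isometrically with the same leaf in $X''$, in an equivariant way.

Multiplying $\theta$ by a power of $\phi^k$, we may assume that the shortest edge of $X$ has length between $10\vol(X'')$ and $10\lambda\vol(X'')$. In particular $\vol(X'')\asymp1$. By bounded cancellation, if two leaves share a segment in one of $X,X''$, then they share the corresponding segment in the other, after removing from each end the volume of that other tree.

\smallskip
{\em A common entry.} Take leaves $l,l'$ and a segment $U$ from Lemma~\ref{anchor}, with $r=\lambda^C$ so large that $U$ contains a translate of every leaf segment made of two edges. Then $U$ is $b$-rigid for the power of two with $|U|/100\leq b<|U|/50$.

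The intersection $U''$ of the same leaves in $X''$ differs from $U$ by at most $1$ at each end. It is rigid as well, for the corresponding power of two in the volume-one metric of $X''$. If it were not, some $g\neq 1$ would translate the middle nine tenths of $U''$ along $l$ by at most $|U''|/100$. Then $g$ would translate the middle half of $U$ along $l$ in $X$ by the same amount, contrary to the choice of $U$. So the pair $(l,l')$ is represented in both overlap lists.

\smallskip
{\em Matching the leaves.} Apply $f^j$ to the two segments of the first entry, find where their images separate, and pull these two points back to $l$. The resulting points $p,q$ are within $\lambda^{-j}$ of the endpoints of $l\cap l'$ in $T^+$, and $[p,q]\supset U$. Do the same with $f'$ and the second entry, obtaining $p'',q''$. Let $\iota:[p,q]\to[p'',q'']$ be the affine map with the correct orientation. By Lemma~\ref{leaves}(a), for a sufficiently large constant $j$ it differs from the true identification by less than one hundredth of the length of the shortest edge of $X''$.

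\smallskip
{\em Reading off $\theta$.} For each orbit of edges of $X$ choose a representative $e\subset U$. Let $e''$ be an edge of $l$ in $X''$ containing the $\iota$-image of the midpoint of $e$, and let $y_e\in e$ be the $\iota$-preimage of the midpoint of $e''$. By the normalisation, every leaf which crosses $e$ in $X$ crosses $e''$ in $X''$, at the same position relative to $e$. So whenever $ge\subset U$, the point $\iota(gy_e)$ lies in the interior of $ge''$.

Let $W$ be the graph whose vertices are the edges of $X$, two being joined if they form a leaf turn. There are equivariant maps $W\to X$ and $W\to X''$, linear on edges, which send $ge$ to the midpoints of $ge$ and $ge''$ respectively. Every orbit of edges of $W$ is represented in $U$. So $\iota$ allows us to compute the image of each edge of $W/F$ in $X''/F=X'/F$, as a subpath of the second entry.

The graph $W/F$ has bounded size. Since the Whitehead graphs are connected, $W/F\to X/F$ is surjective on fundamental groups. Lift a basis of $\pi_1(X/F)$ to loops of bounded length in $W/F$, and map these loops to $X'/F$. By equivariance, the resulting homomorphism is the change of marking from $X$ to $\theta^{-1}X'$. Composing it with the known markings of $X/F$ and $X'/F$ gives a compressed representative of $\theta$.

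\smallskip
{\em The algorithm.} Carry out this computation for every pair of entries and both orientations, discarding any choice for which it breaks down. This produces polynomially many compressed endomorphisms. For each of them, run the inversion procedure of Proposition~\ref{fold} for its allotted time, and check that the output is an inverse. Finally, test whether the automorphism conjugates $\phi$ to $\psi$, using the test for inner automorphisms that follows Theorem~\ref{slp}. Everything that is kept is a conjugator, and we have shown that every conjugator occurs up to a power of $\phi$.\qed

\end{document}
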